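\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}

\title[Quantized tori with irrational flux]{The Spectrum of Non-Self-Adjoint Operators on Quantized Tori with Irrational Flux}
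\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Weyl quantizations of complex-valued real-analytic symbols on the two-torus as the flux tends to an irrational number. For every symbol and every irrational flux, the eigenvalue distribution converges for almost every phase, and its limit is carried by a set of $\sigma$-finite length. In each connected region of noncritical energies, the spectrum of the limiting operator either fills the region or has Hausdorff dimension at most one. No genericity or Diophantine condition is imposed. In particular, the almost Mathieu operator with complex coupling $|\lambda|\ne1$ has spectrum of dimension at most one at every irrational frequency. The dimension bound for the spectrum comes from a resultant that treats $E$ and $\overline E$ as independent variables.
\end{abstract}

\maketitle

\section{Introduction}

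Let $f(x,p)=\sum_{m\in\Z^2}\widehat f(m)e^{i(m_1x+m_2p)}$ be a complex-valued real-analytic function on the torus. Put $|m|=|m_1|+|m_2|$ and fix $\rho>0$ with
\[
 \sum_m|\widehat f(m)|e^{\rho|m|}<\infty .
\]
For a flux $\alpha\in\R$ and a complex phase $\zeta=t-iy$, where $t\in\R^2$ and $y\in\mathcal S\coloneqq(-\rho,\rho)^2$, define
\begin{equation}\label{eq:operator}
 (H_\zeta u)_j=\sum_{m\in\Z^2}\widehat f(m)\,e^{im\cdot\zeta}\,
 e^{2\pi i\alpha m_1(j+m_2/2)}\,u_{j+m_2},\qquad j\in\Z.
\end{equation}
If the flux is a reduced fraction $k/N$, this operator preserves $N$-periodic sequences. We denote the resulting $N\times N$ matrix by $H^{k/N}_\zeta$ and its normalized eigenvalue counting measure by $\mu^{k/N}_\zeta$.

For $f=\cos p+\lambda\cos x$ with $\lambda\notin\R$ and flux $1/N$, Klopp and Oltman \cite{KO} found that the eigenvalues accumulate on curves, although the range of $f$ is a parallelogram. We ask how general this loss of a dimension is. We show that it occurs for \emph{every} analytic symbol as soon as the flux has an irrational limit.

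\subsection{Main results}

From now on $\alpha$ is irrational and $H_\zeta$ acts on $\ell^2(\Z)$. Its spectrum depends only on $y$ and is denoted by $\Sigma_y$. Let $\tau(b)=\lim_{L\to\infty}L^{-1}\sum_{j=1}^Lb_{jj}$ be the trace per site, and set
\begin{equation}\label{eq:R}
 R(E,y)\coloneqq\tau\log|H_{-iy}-E|
 =\lim_{\delta\downarrow0}\tfrac12\tau\log\bigl(|H_{-iy}-E|^2+\delta\bigr),
 \qquad
 \mu_y\coloneqq\frac1{2\pi}\Delta_ER(\cdot,y).
\end{equation}
Thus $e^R$ is a Fuglede--Kadison determinant and the probability measure $\mu_y$ is the Brown measure of $H_{-iy}$. By \emph{length} we mean one-dimensional Hausdorff measure.

\begin{theorem}[The limit law]\label{thm:law}
Let $f$ be real-analytic, $\alpha$ irrational, and $y\in\mathcal S$.
\begin{itemize}
\item[\textup{(i)}] \emph{Convergence.} For almost every $t\in\R^2$, the measures $\mu^{k/N}_{t-iy}$ converge weakly to $\mu_y$ as $k/N\to\alpha$.
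\item[\textup{(ii)}] \emph{Dimension.} The measure $\mu_y$ is carried by a set of $\sigma$-finite length. In particular, it is singular with respect to area.
\item[\textup{(iii)}] \emph{Stability.} If $\Sigma_y$ has zero area, the convergence in \textup{(i)} holds for every $t$. It persists when arbitrary matrices of norm $o(1)$ are added to $H^{k/N}_{t-iy}$.
\end{itemize}
\end{theorem}

The spectrum can be much larger than a carrier of $\mu_y$. To describe it, we use that $R(E,\cdot)$ is either convex or identically $-\infty$. Let $\mathcal N$ be the set of energies where the second case occurs. For $E\notin\mathcal N$, let
\begin{equation}\label{eq:face}
 F_y(E)\coloneqq\partial_yR(E,y)\subset\R^2
\end{equation}
be the subdifferential. We call $E$ \emph{critical} if $F_y(E)$ is two-dimensional, and write $\mathcal C_y$ for the set of critical energies.

We call $X\subset\C$ \emph{real-pluripolar} if there is a plurisubharmonic function $\Psi\not\equiv-\infty$ on $\C^2$ with $\Psi(E,\overline E)=-\infty$ for all $E\in X$. A real algebraic curve is the basic example. Every real-pluripolar set has Hausdorff dimension at most one (Lemma~\ref{lem:dimension}).

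\begin{theorem}[The spectrum]\label{thm:spectrum}
Let $f$ be real-analytic and $\alpha$ irrational. The set $\mathcal N$ is polar, and $\mathcal C_y\cup\mathcal N$ is closed for every $y\in\mathcal S$.
\begin{itemize}
\item[\textup{(i)}] \emph{Noncritical energies.} Let $y\in\mathcal S$ be arbitrary, and let $\Omega$ be a component of $\C\setminus(\mathcal C_y\cup\mathcal N)$. Then either $\Omega\subset\Sigma_y$, or $\Sigma_y\cap\Omega$ is real-pluripolar and
\[
 \dim_{\mathrm H}(\Sigma_y\cap\Omega)\le1 .
\]
\item[\textup{(ii)}] \emph{Critical energies.} For all but countably many $y\in\mathcal S$, the set $\mathcal C_y$ lies on countably many real-analytic arcs, and $\dim_{\mathrm H}\partial\Sigma_y\le1$.
\item[\textup{(iii)}] \emph{Spectral arcs.} For $y$ outside a countable union of lines, $\Sigma_y\setminus\mathcal N$ lies on countably many real-analytic arcs.
\end{itemize}
\end{theorem}

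For the symbol of \cite{KO}, the dependence on $y$ is explicit. Put
\[
 c_\lambda\coloneqq\tfrac12\max\{1,|\lambda|\},\qquad
 s_\lambda(y)\coloneqq\max\{|y_2|,\,|y_1|+\log|\lambda|\}-\log^+|\lambda| .
\]

\begin{corr}\label{cor:mathieu}
Let $f=\cos p+\lambda\cos x$ with $\lambda\in\C\setminus\{0\}$, and let $\alpha$ be irrational.
\begin{itemize}
\item[\textup{(i)}] If $|\lambda|\ne1$, then $\Sigma_0$ is real-pluripolar and $\dim_{\mathrm H}\Sigma_0\le1$. In particular, Theorem~\ref{thm:law}\textup{(iii)} applies to all real phases.
\item[\textup{(ii)}] For every $\lambda\neq0$, the set $\Sigma_0$ has connected complement and capacity $c_\lambda$. If $g$ is its Green function, then $\mu_y$ is the equilibrium measure of $\{g\le s_\lambda(y)\}$. Moreover, $\Sigma_y=\{g=s_\lambda(y)\}$ if $s_\lambda$ is differentiable at $y$, and $\Sigma_y=\{g\le s_\lambda(y)\}$ otherwise.
\end{itemize}
\end{corr}

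\begin{rem}
Two cases are not settled here. First, the theorems do not cover fluxes with a rational limit, such as $1/N$, so they do not contain the results of \cite{KO}. Second, for $|\lambda|=1$ every point of $\Sigma_0$ is critical. Theorem~\ref{thm:law}(i),(ii) and Corollary~\ref{cor:mathieu}(ii) apply in that case, which includes the Scottish flag $\lambda=i$. We do not know whether $\Sigma_0$ itself then has zero area.
\end{rem}

\subsection{Interpretation of the results}

At flux zero, $R(E,\cdot)$ is the Ronkin function of $f-E$, and $\mu_0$ is the image of normalized Lebesgue measure under $f$. This measure is usually two-dimensional. At irrational flux we have instead
\begin{equation}\label{eq:max}
 R(E,y)=\max\{\ell_m(E)+m\cdot y:\ m\in\Z^2,\ E\in O_m\},
\end{equation}
where each $\ell_m$ is harmonic on an open set $O_m$; see Corollary~\ref{cor:max}. The terms in \eqref{eq:max} play the part of the competing growth rates in \cite{KO}. An energy outside $\mathcal N$ belongs to $\Sigma_y$ exactly when at least two of them attain the maximum.

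A tie between two harmonic functions usually defines a curve. This proves Theorem~\ref{thm:spectrum}(iii). The argument fails when the two functions coincide identically, and symmetry makes this common at real phases. For the Mathieu symbol with $|\lambda|<1$, the tied terms are the constants $\ell_{(0,1)}=\ell_{(0,-1)}=-\log2$. The spectrum is then the complement of $O_{(0,0)}$, and \eqref{eq:max} gives no information on its size. Theorem~\ref{thm:law}(ii) and Theorem~\ref{thm:spectrum}(i) deal with this situation.

\begin{example}
For $f=e^{ix}+e^{ip}$, the spectrum $\Sigma_0$ is the closed unit disc and $\mu_0$ is uniform on the unit circle \cite{FJLX}. Here $R(E,y)=\max\{\log|E|,y_1,y_2\}$, so $\mathcal C_0$ is the unit circle. Thus the first alternative in Theorem~\ref{thm:spectrum}(i) occurs, and the bound one cannot be lowered.
\end{example}

\begin{example}
Theorem~\ref{thm:law}(ii) fails for continuous symbols, as one sees by taking $f=\gamma(x)$ with $\gamma$ a measure-preserving Peano curve. It also fails for two frequencies, already for multiplication by $\cos(2\pi\alpha_1j)+i\cos(2\pi\alpha_2j)$.
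\end{example}

\subsection{Relation to earlier work}

For banded Toeplitz matrices, concentration of the eigenvalues on curves is the theorem of Schmidt and Spitzer \cite{SS} and Hirschman \cite{Hi}. For variable coefficients it has been seen in numerical experiments; see Trefethen and Chapman \cite{TC} and the discussion in \cite{GS}. It was established for the Mathieu symbol at flux $1/N$ by Becker and Oltman \cite{BO} and Klopp and Oltman \cite{KO}. Becker and Oltman propose the irrational case as a direction for further work. At flux $1/N$, small random perturbations restore a two-dimensional Weyl law \cite{CZ,Vo}. Corollary~\ref{cor:mathieu}(i) shows that this cannot happen at irrational flux when $|\lambda|\ne1$.

Spectra of non-self-adjoint quasi-periodic operators have been determined for special classes, starting with Sarnak \cite{Sa}; see \cite{FJLX,WYZ1,WYZ2}. For Schr\"odinger operators with complex analytic potentials, Wang, Wang, You and Zhou \cite{WWYZ} prove convergence of the Dirichlet eigenvalue distributions and a Thouless formula. They assume that the zero set of the Lyapunov exponent has zero area. To our knowledge, the literature contains no dimension bound for general analytic symbols.

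Formula \eqref{eq:max} is a determinant form of Avila's global theory \cite{Av}. For banded operators it is essentially contained in the work of Avila, Jitomirskaya and Sadel \cite{AJS}. The word \emph{critical} is chosen to match Avila's terminology for $f=\cos p+V(x)$. We use \eqref{eq:max} as a tool. We give a direct proof because our operators have infinite range and because its main lemma is needed again for Theorem~\ref{thm:spectrum}(i). The idea that a determinant cannot be small along a long orbit segment comes from Jitomirskaya \cite{Ji}. Zeros of finite-volume determinants in the phase variable were studied in \cite{GoS,HS,WWYZ}.

The main new statements are Theorem~\ref{thm:law}(ii) and Theorem~\ref{thm:spectrum}(i). The first relies on Wolff's refinement \cite{Wo} of the Jones--Wolff theorem \cite{JW}. The second relies on the theorem of Bedford and Taylor on negligible sets \cite{BT}.

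\subsection{Outline of the proof}\mbox{}

\noindent\textbf{Reduction to determinants.}
Section~\ref{sec:prelim} shows that failure of invertibility makes a determinant of size $q$ exponentially small at about $q/2$ separated phases. Where $R(E,\cdot)$ is differentiable, the determinant has too few zeros for this to happen. This gives \eqref{eq:max}.

\noindent\textbf{The limit law.}
By \eqref{eq:max}, the potential of $\mu_y$ touches one of countably many harmonic minorants at each point outside $\mathcal N$. Section~\ref{sec:law} bounds $\mu_y$ by harmonic measure on the contact sets.

\noindent\textbf{Noncritical energies.}
Section~\ref{sec:spectrum} collects the zeros of a periodic determinant near the unit circle and forms their resultant with their reflections. On the spectrum this resultant is at most $e^{-cq^2}$. Its holomorphic extension in $(E,\overline E)$ is at least $e^{-o(q^2)}$ at points arbitrarily close to a given boundary point of the spectrum. Such a jump is possible only on a pluripolar set.

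Section~\ref{sec:mathieu} treats the Mathieu symbol. Appendix~\ref{app} contains the finite-volume estimates.

\subsection{Notation}

The main symbols are listed below. We write $\T$ for the unit circle and $\D(z,s)$ for the disc with center $z$ and radius $s$.

\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
\textbf{Symbol}&\textbf{Meaning}&\textbf{Definition}\\ \hline
$H_\zeta$, $H^{k/N}_\zeta$&Operator and rational approximants&\eqref{eq:operator}\\
$R$, $\mu_y$&Logarithmic determinant and Brown measure&\eqref{eq:R}\\
$F_y(E)$&Subdifferential of $R(E,\cdot)$&\eqref{eq:face}\\
$\ell_m$, $O_m$&Harmonic growth rates and their domains&Corollary~\ref{cor:max}\\
$a^y$, $a(\theta)$&Complex translates of an operator $a$&\eqref{eq:translates}\\
$h$, $q$&$2\pi\alpha$, and a convergent denominator of $\alpha$&Section~\ref{sec:prelim}\\
$X_q$&Admissible truncation&\eqref{eq:admissible}\\
$Q_q$, $\Phi_q$&Polynomial of zeros, normalized resultant&\eqref{eq:resultant}\\ \hline
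\end{tabular}
\end{center}

\section{Preliminary reductions}\label{sec:prelim}

\subsection{The rotation algebra and rational approximation}

Put $h=2\pi\alpha$ and $(W(m)u)_j=e^{ihm_1(j+m_2/2)}u_{j+m_2}$. These unitaries satisfy
\begin{equation}\label{eq:weyl}
 W(m)W(n)=e^{ih(m_2n_1-m_1n_2)/2}\,W(m+n).
\end{equation}
They generate the irrational rotation $C^*$-algebra $\mathcal A$, which is simple and hence universal for \eqref{eq:weyl}. The trace $\tau$ is faithful on $\mathcal A$, and $\tau(W(m))=0$ for $m\ne0$. The maps $W(m)\mapsto e^{im\cdot t}W(m)$, $t\in\R^2$, and $W(m)\mapsto W(\gamma m)$, $\gamma\in SL_2(\Z)$, are trace-preserving automorphisms.

For $a=\sum\widehat a(m)W(m)$ with exponentially decaying coefficients, write
\begin{equation}\label{eq:translates}
 a^y\coloneqq\sum_m\widehat a(m)e^{m\cdot y}W(m),\qquad
 a(\theta)\coloneqq\sum_m\widehat a(m)e^{im_1\theta}W(m).
\end{equation}
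We identify $f$ with $H_0$, so that $H_{-iy}-E=(f-E)^y$.

In a finite von Neumann algebra, $\tau\log|\cdot|$ is additive on products \cite{FuK} and plurisubharmonic along holomorphic families \cite{Br}. The function $\tau\log|H_{t-iy}-E|$ does not depend on $t$. Hence $R(E,\cdot)$ is convex or identically $-\infty$. Also, $R(\cdot,y)$ is subharmonic and equals $\log|E|+o(1)$ at infinity, so $\mathcal N$ is polar.

Set
\[
 D_{k/N}(E,\zeta)\coloneqq\det\bigl(H^{k/N}_\zeta-E\bigr).
\]
At flux $k/N$, conjugation by $W(n)$ translates $\zeta$ by $2\pi(k/N)(n_2,-n_1)$. Thus $D_{k/N}$ has period $2\pi/N$ in each component of $\zeta$.

\begin{prop}\label{prop:stable}
Suppose $E_0\notin\Sigma_{y_0}$. There is a neighborhood $V$ of $(E_0,y_0)$ with the following properties. For $(E,y)\in V$, $t\in\R^2$, and $k/N$ near $\alpha$, the matrices $H^{k/N}_{t-iy}-E$ have uniformly bounded inverses, and
\begin{equation}\label{eq:stable}
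 N^{-1}\log|D_{k/N}(E,t-iy)|\longrightarrow R(E,y)
\end{equation}
uniformly as $k/N\to\alpha$. Moreover, $R(E,y)=\ell(E)+m\cdot y$ on $V$, with $\ell$ harmonic and $m\in\Z^2$.
\end{prop}

\begin{proof}
\textbf{Invertibility.}
The inverse $b$ of $(f-E_0)^{y_0}$ has a smooth orbit under real translations of the phase. Its Fourier coefficients therefore lie in $\ell^1(\Z^2)$. Let $\#_\beta$ be the product on $\ell^1(\Z^2)$ defined by \eqref{eq:weyl} at flux $\beta$. By dominated convergence, it is jointly continuous in its two factors and in $\beta$. Hence $\|1-b\,\#_\beta\,(f-E)^y\|_{\ell^1}\le1/2$ for $(E,y,\beta)$ near $(E_0,y_0,\alpha)$. This bounds the inverses of the matrices by $2\|b\|_{\ell^1}$.

\textbf{The determinant.}
At flux $k/N$, the matrix $W(m)$ has trace zero unless $m\in N\Z^2$. Also $N\to\infty$ as $k/N\to\alpha$. So the normalized trace of any polynomial in $|H^{k/N}_{t-iy}-E|^2$ converges uniformly to the corresponding value of $\tau$. The spectra of these positive operators stay in a fixed compact subset of $(0,\infty)$. Approximating the logarithm by polynomials gives \eqref{eq:stable}.

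\textbf{The slope.}
The left side of \eqref{eq:stable} is pluriharmonic in $(E,\zeta)$, and so is its limit. Since the limit is independent of $t$, it has the form $\ell(E)+m\cdot y$ with $\ell$ harmonic and $m\in\R^2$. The winding number of $D_{k/N}$ over a period $2\pi/N$ of $\zeta_j$ is the mean of $(iN)^{-1}\partial_{\zeta_j}\log D_{k/N}$. It converges to $m_j$, which is therefore an integer.
\end{proof}

\subsection{Finite-volume determinants}

Fix $E\notin\mathcal N$, put $a=f-E$, and abbreviate $R(y)=R(E,y)$ until the end of the proof of Proposition~\ref{prop:differentiable}. Fix $0<r<\rho/2$. For $|\Im\theta|\le r$,
\begin{equation}\label{eq:entries}
 |a(\theta)_{jl}|\le Ce^{-2r|j-l|},\qquad
 a(\theta)_{j+n,l+n}=a(\theta+nh)_{jl}.
\end{equation}
The letter $q$ always denotes the denominator of a continued fraction convergent of $\alpha$. Let $P$ be the restriction to $I=\{1,\dots,q\}$, and put
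\[
 d_j\coloneqq\min\{j-1,q-j\},\qquad
 J\coloneqq\{j\in I:d_j\ge q/4\},\qquad
 \Lambda_s\coloneqq\diag(e^{-sd_j})_{j\in I}.
\]
The set $J$ is an interval of $q/2+O(1)$ integers. An \emph{admissible truncation} of $a$ is a sequence of $q\times q$ matrices
\begin{equation}\label{eq:admissible}
 X_q(\theta)=Pa(\theta)P+\Lambda_rB_q(\theta)\Lambda_r,
\end{equation}
where $B_q$ is holomorphic and $2\pi$-periodic on $|\Im\theta|\le r$, and $\sup_{q,\theta}\|B_q(\theta)\|<\infty$. The second term is a boundary condition.

\begin{lemma}\label{lem:finite}
The following statements hold as $q\to\infty$.
\begin{itemize}
\item[\textup{(i)}] Every admissible truncation satisfies, uniformly for $|\Im\theta|\le r$,
\[
 q^{-1}\log|\det X_q(\theta)|\le R(-\Im\theta,0)+o(1).
\]
\item[\textup{(ii)}] There are an admissible truncation and real numbers $\theta_q$ with $|\det X_q(\theta_q)|\ge e^{qR(0)}$.
\item[\textup{(iii)}] Suppose that $a$ is not invertible. Let $X_q$ be any admissible truncation and $0<\eps\le r/2$. For all large $q$ there is a real $\theta_q'$ such that
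\[
 q^{-1}\log|\det X_q(\theta_q'-jh)|\le\frac{R(0,\eps)+R(0,-\eps)}2-\frac\eps5
 \qquad\text{for all }j\in J.
\]
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app}. Since $\dist(j\alpha,\Z)\ge1/(2q)$ for $0<|j|<q$, the phases in (iii) are $\pi/q$-separated modulo $2\pi$. Their images on $\T$ are $2/q$-separated. We use this through the next lemma.

\begin{lemma}\label{lem:separated}
Let $\Xi$ be a finite $2/q$-separated subset of $\R$ or of $\T$. For $w\in\C$, let $\xi(w)$ be a point of $\Xi$ nearest to $w$. There is an absolute constant $C$ such that, for all $\delta>0$,
\[
 \sum_{\xi\in\Xi\setminus\{\xi(w)\}}\log^+\frac\delta{|\xi-w|}\le C\delta q .
\]
\end{lemma}

\begin{proof}
The number $n(s)$ of points of $\Xi$ in $\D(w,s)$ is at most $1+Cqs$. The sum equals $\int_0^\delta(n(s)-1)_+\,s^{-1}\dd s$.
\end{proof}

\subsection{The maximum formula}

\begin{prop}\label{prop:differentiable}
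If $E\notin\mathcal N$ and $R(E,\cdot)$ is differentiable at $y$, then $E\notin\Sigma_y$.
\end{prop}

\begin{proof}
Translating $f$, we may assume $y=0$. Suppose that $a$ is not invertible. By differentiability, we can fix $0<\eps\le r/2$ with
\[
 \tfrac12\bigl(R(0,\eps)+R(0,-\eps)\bigr)\le R(0)+\eps/10 .
\]
Take $X_q$ and $\theta_q$ from Lemma~\ref{lem:finite}(ii). Put $s=\partial_{y_1}R(0)$ and
\[
 G(\theta)\coloneqq e^{-qR(0)-isq\theta}\det X_q(\theta).
\]
Then $|G(\theta_q)|\ge1$. For every sufficiently small fixed $\eta>0$ and all large $q$, differentiability and Lemma~\ref{lem:finite}(i) give
\[
 \log|G|\le M\coloneqq\eta q/200\qquad\text{for }|\theta-\theta_q|\le4\eta .
\]

\textbf{Few zeros.}
By Jensen's formula, $G$ has at most $2M$ zeros $w_l$ in $|\theta-\theta_q|\le2\eta$. Put $G_0=G/\prod_l((\theta-w_l)/2\eta)$. Then $|G_0(\theta_q)|\ge1$, and $|G_0|\le e^M$ on the larger disc by the maximum principle. Harnack's inequality for $M-\log|G_0|$ gives
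\begin{equation}\label{eq:cartan}
 \log|G(\theta)|\ge-2M-\sum_l\log^+\frac{2\eta}{|\theta-w_l|},
 \qquad|\theta-\theta_q|\le\eta .
\end{equation}

\textbf{Many small values.}
By Lemma~\ref{lem:finite}(iii), we have $\log|G|\le-\eps q/10$ at the points $\theta_q'-jh+2\pi\Z$, $j\in J$. Let $\Xi$ be the set of these points within $\eta$ of $\theta_q$. By equidistribution, $\Xi$ has at least $\eta q/7$ elements for large $q$. Remove the nearest point to each $w_l$. At least $\eta q/8$ points remain. Average \eqref{eq:cartan} over them and use Lemma~\ref{lem:separated}. The result is $\eps q/10\le CM=C\eta q/200$, with $C$ absolute. This is false for small $\eta$.
\end{proof}

Let $O_m$ be the set of $E\notin\mathcal N$ such that $R(E,\cdot)$ has gradient $m$ at some point of $\mathcal S$. For $E\in O_m$, write $\ell_m(E)+m\cdot y$ for the supporting affine function of slope $m$.

\begin{corr}\label{cor:max}
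The set $\mathcal N$ is closed, and the following statements hold.
\begin{itemize}
\item[\textup{(i)}] The set $O_m$ is open, it is empty unless $m\in\Z^2$, and $\ell_m$ is harmonic on it.
\item[\textup{(ii)}] For $E\notin\mathcal N$, formula \eqref{eq:max} holds, with finitely many terms needed locally in $y$. The set $F_y(E)$ is the convex hull of the maximizing slopes. It is a single point if and only if $E\notin\Sigma_y$.
\item[\textup{(iii)}] The function $R$ is continuous on $(\C\setminus\mathcal N)\times\mathcal S$. On this set, as $k/N\to\alpha$,
\begin{equation}\label{eq:maxdet}
 N^{-1}\log\max_{t\in\R^2}|D_{k/N}(E,t-iy)|\longrightarrow R(E,y).
\end{equation}
\item[\textup{(iv)}] Let $E_0\notin\mathcal N$, let $K\subset\mathcal S$ be compact, and let $F$ be convex. If $F_y(E_0)\subset F$ for all $y\in K$, then $F_y(E)\subset F$ for all $y\in K$ and all $E$ near $E_0$.
\end{itemize}
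\end{corr}

\begin{proof}
By Propositions~\ref{prop:stable} and~\ref{prop:differentiable}, for $E\notin\mathcal N$ the set $\{y:E\notin\Sigma_y\}$ is exactly the set of differentiability points of $R(E,\cdot)$. In particular, it is dense. Proposition~\ref{prop:stable} now gives (i), and $\mathcal N$ is the complement of $\bigcup_mO_m$.

The gradients of $R(E,\cdot)$ are locally bounded and integral, so they take locally finitely many values. Thus \eqref{eq:max} holds on a dense set with locally finitely many terms, and everywhere by continuity. This proves (ii).

Convex functions that converge on a dense subset of $\mathcal S$ converge locally uniformly \cite[Theorem~10.8]{Ro}. Apply this, using Proposition~\ref{prop:stable}, to $R(E_n,\cdot)$ with $E_n\to E$ and to the left side of \eqref{eq:maxdet}. This proves (iii).

If (iv) fails, there are $E_n\to E_0$, $y_n\to y\in K$, and vertices $m_n\notin F$ of $F_{y_n}(E_n)$. By (iii) the lattice points $m_n$ are bounded, so we may assume that they all equal $m$. Passing to the limit gives $m\in F_y(E_0)\subset F$, a contradiction.
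\end{proof}

\section{The limit law}\label{sec:law}

In this section we translate $f$ so that $y=0$, and write $u=R(\cdot,0)$ and $\mu=\mu_0$.

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:law}\textup{(i)} and \textup{(iii)}]
Logarithmic potentials of probability measures on a fixed disc are bounded in $L^2_{\mathrm{loc}}$. If they converge almost everywhere, they converge in $L^1_{\mathrm{loc}}$, and the measures converge weakly. It therefore suffices to prove convergence of the potentials for almost every $E$.

\textbf{Almost every phase.}
Fix $E\notin\mathcal N$. Periodicity and Cauchy's estimates give
\[
 D_{k/N}(E,t)=\sum_{m\in\Z^2}c_me^{iNm\cdot t},\qquad|c_m|\le e^{N(C-r|m|)} .
\]
Choose $K$, independent of $k/N$, with $\sum_{|m|>K}|c_m|\le e^{N(u(E)-2)}$. For a nonzero trigonometric polynomial $T$ of degree at most $K$ in two variables, the Remez inequality in each variable gives
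\[
 \operatorname{meas}\{t\in[0,2\pi]^2:|T(t)|\le s\max|T|\}\le C_Ks^{c_K},\qquad c_K>0 .
\]
Fix $0<\delta<1$ and apply this to the terms with $|m|\le K$, in the variable $Nt$. By \eqref{eq:maxdet}, for all $k/N$ close enough to $\alpha$,
\[
 \operatorname{meas}\bigl\{t\in[0,2\pi]^2:\bigl|N^{-1}\log|D_{k/N}(E,t)|-u(E)\bigr|>\delta\bigr\}\le Ce^{-c\delta N}.
\]
There are $O(N)$ such fractions with denominator $N$. By the Borel--Cantelli lemma, $N^{-1}\log|D_{k/N}(E,t)|\to u(E)$ for almost every $t$. Since $\mathcal N$ has zero area, Fubini's theorem proves (i).

\textbf{Every phase.}
For $E\notin\Sigma_0$, Proposition~\ref{prop:stable} gives convergence of the potentials for all $t$, together with a uniform bound on the inverses. A perturbation of norm $o(1)$ then changes $N^{-1}\log|\det|$ by $o(1)$. This proves (iii).
\end{proof}

\subsection{Contact sets and harmonic measure}

Call a nonpolar compact set \emph{regular} if the unbounded component of its complement is regular for the Dirichlet problem. We use two published results.
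\begin{itemize}
\item (Wolff \cite[Theorem~1]{Wo}.) The harmonic measure at infinity of a regular compact subset of $\C$ is carried by a set of $\sigma$-finite length.
\item (Ancona \cite{An}; see also the first remark in \cite{Wo}.) Every compact subset of $\C$ is the union of a polar set and countably many regular compact sets.
\end{itemize}
The comparison of Riesz measures in the next proof is a form of Grishin's lemma; see \cite{So}.

\begin{lemma}\label{lem:contact}
Let $v\ge0$ be continuous and subharmonic on an open set $O\subset\C$, with Riesz measure $\nu$. The restriction of $\nu$ to $\{v=0\}$ is carried by a set of $\sigma$-finite length.
\end{lemma}

\begin{proof}
Polar sets have zero length. By Ancona's theorem it is enough to treat a regular compact set $K\subset\{v=0\}$ contained in an open disc $\D_0$ with $\overline{\D_0}\subset O$. Let $g_K$ be the Green function of $K$ with pole at infinity, extended by zero. Its Riesz measure $\omega$ is the harmonic measure at infinity.

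Choose $C$ with $v\le Cg_K$ on $\partial\D_0$. Both functions vanish on $K$, and $g_K$ is harmonic off $K$. Hence $v\le Cg_K$ on $\D_0$. Jensen's formula at $z\in K$ gives, for all small $s$,
\[
 \int_0^s\nu(\D(z,s'))\frac{\dd s'}{s'}\le C\int_0^s\omega(\D(z,s'))\frac{\dd s'}{s'}<\infty .
\]
Therefore $\liminf_{s\to0}\nu(\D(z,s))/\omega(\D(z,s))\le C$ at every $z\in K\cap\supp\nu$. By differentiation of measures \cite[Lemma~2.13]{Ma}, we get $\nu|_K\le C\omega$. Wolff's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}\textup{(ii)}]
By Corollary~\ref{cor:max}, the function $u-\ell_m$ is nonnegative, continuous, and subharmonic on $O_m$. Its Riesz measure is $\mu|_{O_m}$. By \eqref{eq:max},
\[
 \C=\mathcal N\cup\bigcup_{m\in\Z^2}\{E\in O_m:u(E)=\ell_m(E)\}.
\]
The set $\mathcal N$ has zero length, and Lemma~\ref{lem:contact} applies to each of the other sets.
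\end{proof}

\section{The spectrum away from critical energies}\label{sec:spectrum}

Until Section~\ref{sec:arcs} we translate $f$ so that $y=0$, and write $\Sigma=\Sigma_0$. For a disc $U$, let $U^*$ be its complex conjugate.

\subsection{A resultant in two energy variables}

At a noncritical point of $\Sigma\setminus\mathcal N$, the set $F_0(E)$ is a segment. The following proposition is the main step.

\begin{prop}\label{prop:resultant}
Let $E_0\notin\mathcal N$, and suppose that $F=F_0(E_0)$ is a nondegenerate segment. There are a disc $U$ centered at $E_0$, a constant $c>0$, and plurisubharmonic functions $\Phi_q\colon U\times U^*\to[-\infty,\infty)$, uniformly bounded above, such that $\Phi\coloneqq\limsup_q\Phi_q$ satisfies
\begin{align}
 \Phi(E,\overline E)&\le-c&&\text{if }E\in U\cap\Sigma,\label{eq:small}\\
 \Phi(E,\overline{E_1})&\ge0&&\text{if }E\in U\setminus\Sigma,\ E_1\in U,\ F_0(E_1)=F.\label{eq:large}
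\end{align}
\end{prop}

\begin{proof}
\textbf{Normalization.}
Let $m^\pm$ be the endpoints of $F$. The automorphism associated with $\gamma\in SL_2(\Z)$ preserves $\Sigma$ and, after decreasing $\rho$, analyticity. It replaces $R(E,y)$ by $R(E,\gamma^Ty)$ and $F$ by $\gamma F$. So we may assume that
\[
 m^+-m^-=(\kappa,0),\qquad\kappa\ge1 .
\]
Fix $0<\eps\le\min\{r/2,1/10\}$ so that $R(E_0,y)=R(E_0,0)+\max_\pm m^\pm\cdot y$ on a neighborhood of $[-\eps,\eps]^2$. We will choose $\eta>0$ much smaller than $\eps$. Below, constants $C$ depend only on $F$.

By Corollary~\ref{cor:max}(iv) and Proposition~\ref{prop:stable}, we can choose $U$ so that, for $E$ in its closure,
\[
 F_y(E)\subset F\quad\text{for }y\in[-\eps,\eps]^2,\qquad
 F_{(\pm\eta,0)}(E)=\{m^\pm\}.
\]
Thus $R(E,\cdot)$ is affine in $y_2$ on this square, and
\begin{equation}\label{eq:flat}
 \tfrac12\bigl(R(E,(0,\eps))+R(E,(0,-\eps))\bigr)=R(E,0).
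\end{equation}
Moreover, $(f-E)^{(y_1,0)}$ is invertible for all $|y_1|<\eps$ except the finitely many corners of $R(E,(\cdot,0))$.

\textbf{Periodic truncations and their zeros.}
For $a=f-E$, put
\[
 X_q(E,\theta)_{jl}\coloneqq\sum_{n\in\Z}a(\theta)_{j,l+nq},\qquad j,l\in I .
\]
For $n\ne0$ we have $|j-l-nq|\ge d_j+d_l+(|n|-1)q$. By \eqref{eq:entries}, this truncation is admissible. Replacing $\alpha$ by its convergent $k/q$ in the definition of $X_q$ gives $H^{k/q}_{(\theta,0)}-E$. Since $|\alpha-k/q|\le q^{-2}$,
\[
 \bigl\|X_q(E,\theta)-(H^{k/q}_{(\theta,0)}-E)\bigr\|
 \le\frac{2\pi}{q^2}\sum_m|\widehat f(m)|e^{r|m_1|}|m_1|(q+|m_2|)=O(q^{-1}).
\]
Regard $X_q$ as a function of $z=e^{i\theta}$. Proposition~\ref{prop:stable} shows that
\begin{equation}\label{eq:periodic-limit}
 q^{-1}\log|\det X_q|\longrightarrow R\bigl(E,(\log|z|,0)\bigr)
\end{equation}
locally uniformly on $|\log|z||<\eps$, off the finitely many circles given by the corners. By compactness, for large $q$ there are no zeros on the boundary of
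\[
 A\coloneqq\{e^{-\eta}<|z|<e^\eta\}
\]
for any $E\in U$.

Let $z_1(E),\dots,z_{n_q}(E)$ be the zeros in $A$, with multiplicity. By the argument principle, their number is independent of $E$, and their symmetric polynomials are holomorphic in $E$. The subharmonic functions in \eqref{eq:periodic-limit} are uniformly bounded above, so they also converge in $L^1_{\mathrm{loc}}$. Hence
\begin{equation}\label{eq:sigma}
 q^{-1}\sum_l\delta_{z_l(E)}\longrightarrow\sigma_E ,
\end{equation}
where $\sigma_E$ is a rotation-invariant measure of mass $\kappa$ with compact support in $A$. In particular, $n_q/q\to\kappa$. Define
\begin{equation}\label{eq:resultant}
 Q_q(E,z)\coloneqq\prod_l\bigl(z-z_l(E)\bigr),\qquad
 \Phi_q(E,E')\coloneqq\frac1{q^2}\log\Bigl|\prod_{l,l'}\Bigl(1-z_l(E)\,\overline{z_{l'}(\overline{E'})}\Bigr)\Bigr| .
\end{equation}
The second product is holomorphic on $U\times U^*$. So the $\Phi_q$ are plurisubharmonic, and they are uniformly bounded above.

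\textbf{The lower bound.}
Let $E,E_1$ be as in \eqref{eq:large}. Since $E\notin\Sigma$, the zeros $z_l(E)$ stay a fixed distance from $\T$ for large $q$. Since $F_0(E_1)=F$, the only corner of $R(E_1,(\cdot,0))$ in $(-\eps,\eps)$ is at zero. So $\max_l\dist(z_l(E_1),\T)\to0$, and $\sigma_{E_1}$ is uniform on $\T$. The factors in \eqref{eq:resultant} are therefore bounded away from zero, and \eqref{eq:sigma} gives
\[
 \Phi_q(E,\overline{E_1})\longrightarrow\iint\log|1-z\overline w|\dd\sigma_E(z)\dd\sigma_{E_1}(w)
 =\kappa\int\log^+|z|\dd\sigma_E(z)\ge0 .
\]

\textbf{Small values of the polynomial.}
Now fix $E\in U\cap\Sigma$ and omit it from the notation. All remaining estimates hold for $q$ large, depending on $E$. Uniformly on $\partial A$,
\[
 q^{-1}\log|Q_q(z)|\longrightarrow\int\max\{\log|z|,\log|w|\}\dd\sigma_E(w)\in[-\kappa\eta,\kappa\eta].
\]
On $\partial A$, the right side of \eqref{eq:periodic-limit} is within $C\eta$ of $R(E,0)$. The function $\det X_q/Q_q$ has no zeros in $\overline A$. The maximum principle gives
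\begin{equation}\label{eq:Qbounds}
 |Q_q|\le e^{C\eta q}\ \text{ on }|z|\le e^\eta,\qquad
 \Bigl|\frac1q\log\Bigl|\frac{\det X_q}{Q_q}\Bigr|-R(E,0)\Bigr|\le C\eta\ \text{ on }\overline A .
\end{equation}
Choose $\eta$ with $C\eta\le\eps/30$. By Lemma~\ref{lem:finite}(iii), \eqref{eq:flat}, and \eqref{eq:Qbounds}, there is a $2/q$-separated set $\Xi\subset\T$ of $q/2+O(1)$ points with
\begin{equation}\label{eq:Qsmall}
 \log|Q_q(\xi)|\le-\eps q/6,\qquad\xi\in\Xi .
\end{equation}

\textbf{The zeros approach the circle exponentially.}
For $0<\delta<1$ and $\xi\in\T$, write
\[
 \log|Q_q(\xi)|=\sum_l\log\max\{|\xi-z_l|,\delta\}-\sum_l\log^+\frac\delta{|\xi-z_l|}.
\]
By \eqref{eq:sigma}, the first sum divided by $q$ converges uniformly in $\xi$. Its limit is at least
\[
 \int\log|\xi-w|\dd\sigma_E(w)=\int\log^+|w|\dd\sigma_E(w)\ge0 .
\]
Summing \eqref{eq:Qsmall} over $\Xi$, we obtain
\[
 \sum_l\sum_{\xi\in\Xi}\log^+\frac\delta{|\xi-z_l|}\ge\frac{\eps q^2}{13}.
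\]
By Lemma~\ref{lem:separated}, the inner sum is at most $-\log\dist(z_l,\T)+C\delta q$. Taking $\delta$ small compared with $\eps$ gives
\begin{equation}\label{eq:near}
 \prod_l\dist(z_l,\T)\le e^{-\eps q^2/14}.
\end{equation}

\textbf{The upper bound.}
We claim that
\begin{equation}\label{eq:reflection}
 |Q_q(1/\overline{z_l})|\le C\eta^{-1}e^{C\eta q}\dist(z_l,\T).
\end{equation}
If $|\log|z_l||\ge\eta/2$, this follows from the first bound in \eqref{eq:Qbounds}. Otherwise the segment from $z_l$ to $1/\overline{z_l}$ lies in $|z|\le e^{\eta/2}$ and has length at most $3\dist(z_l,\T)$. Since $Q_q(z_l)=0$, Cauchy's estimate for $Q_q'$ gives \eqref{eq:reflection}. Finally,
\[
 e^{q^2\Phi_q(E,\overline E)}=\prod_l|z_l|^{n_q}\,|Q_q(1/\overline{z_l})| .
\]
By \eqref{eq:near} and \eqref{eq:reflection}, $\Phi(E,\overline E)\le C\eta-\eps/14$. The constant $C$ does not depend on $\eta$ or $E$. For $\eta$ small enough we obtain \eqref{eq:small} with $c=\eps/20$.
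\end{proof}

\subsection{Pluripolarity and the dichotomy}

Write $\Phi^*$ for the upper semicontinuous regularization of $\Phi$. We use three published results.
\begin{itemize}
\item (Bedford--Taylor \cite{BT}; see \cite[Section~4.7]{Kl}.) If $\Phi$ is the upper limit of a sequence of plurisubharmonic functions that is uniformly bounded above, then $\{\Phi<\Phi^*\}$ is pluripolar.
\item (Josefson; see \cite[Section~4.7]{Kl}.) A countable union of locally pluripolar subsets of $\C^2$ lies in $\{\Psi=-\infty\}$ for some plurisubharmonic $\Psi\not\equiv-\infty$ on $\C^2$.
\item (Marstrand; see \cite[Chapter~10]{Ma}.) If a Borel set $X\subset\R^2$ has dimension greater than one, then in some direction a set of parallel lines of positive measure meets $X$ in sets of positive dimension.
\end{itemize}

\begin{lemma}\label{lem:dimension}
A real-pluripolar set has Hausdorff dimension at most one.
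\end{lemma}

\begin{proof}
We may take the set to be $X=\{E:\Psi(E,\overline E)=-\infty\}$, which is Borel. Real linear coordinates $(s_1,s_2)$ on the $E$-plane extend to complex linear coordinates on $\C^2$, in which $\{(E,\overline E)\}$ becomes $\R^2$. The set of $s_2\in\C$ with $\Psi(\cdot,s_2)\equiv-\infty$ is polar, so it has zero length. For every other real $s_2$, the corresponding slice of $X$ is polar and has dimension zero. This holds in every direction, and Marstrand's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}\textup{(i)}]
We have seen that $\mathcal N$ is closed and polar. By Corollary~\ref{cor:max}(iv), $\mathcal C_0\cup\mathcal N$ is closed.

\textbf{The boundary is real-pluripolar.}
For a lattice segment $F$, let $Z_F$ be the set of $E\in\partial\Sigma\setminus\mathcal N$ with $F_0(E)=F$. These countably many sets cover $\partial\Sigma\cap\Omega$. Take $E_0\in Z_F$ and apply Proposition~\ref{prop:resultant}. Each $E_1\in Z_F\cap U$ is a limit of points $E\notin\Sigma$. So \eqref{eq:large} and \eqref{eq:small} give
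\begin{equation}\label{eq:jump}
 \Phi^*(E_1,\overline{E_1})\ge0>-c\ge\Phi(E_1,\overline{E_1}).
\end{equation}
By the Bedford--Taylor theorem, $\{(E_1,\overline{E_1}):E_1\in Z_F\cap U\}$ is pluripolar. Countably many discs $U$ cover $Z_F$. Josefson's theorem shows that $\partial\Sigma\cap\Omega$ is real-pluripolar.

\textbf{No interior points.}
Suppose that $\Omega\not\subset\Sigma$ and that $\Sigma\cap\Omega$ has nonempty interior $V$. Since $\Omega$ is connected, $\partial V$ meets $\Omega$. Take a point of $V$ close to $\partial V\cap\Omega$, and the largest open disc in $V$ centered there. Its closure lies in $\Sigma$ and contains a point $E_0\in\partial\Sigma\cap\Omega$. Apply Proposition~\ref{prop:resultant} at $E_0$.

Choose small $e_1,e_2\in\C$, linearly independent over $\R$, such that $E_0+[0,1]e_1+[0,1]e_2$ lies in this closed disc. Use the complex coordinates
\[
 (E,E')=\bigl(E_0+s_1e_1+s_2e_2,\ \overline{E_0}+s_1\overline{e_1}+s_2\overline{e_2}\bigr).
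\]
We may assume that $U\times U^*$ contains the bidisc $|s_1|,|s_2|\le2$. On it $\Phi_q\le M$ for some $M\ge0$. By \eqref{eq:small}, $\Phi\le-c$ on $[0,1]^2$.

Let $\omega_s$ be harmonic measure at $s$ for $\D(0,2)\setminus[0,1]$, with $\omega_s=\delta_s$ for $s\in[0,1]$. Subharmonicity in each variable gives $\Phi_q(s_1,s_2)\le\iint\Phi_q\dd\omega_{s_1}\dd\omega_{s_2}$. By Fatou's lemma,
\[
 \Phi(s_1,s_2)\le M-(M+c)\,\omega_{s_1}([0,1])\,\omega_{s_2}([0,1]).
\]
Since $\omega_s([0,1])\to1$ as $s\to0$, we get $\Phi^*(E_0,\overline{E_0})\le-c$. This contradicts \eqref{eq:jump} with $E_1=E_0$.

Thus $\Omega\not\subset\Sigma$ implies $\Sigma\cap\Omega=\partial\Sigma\cap\Omega$. This set is real-pluripolar, and Lemma~\ref{lem:dimension} bounds its dimension.
\end{proof}

\subsection{Critical energies and spectral arcs}\label{sec:arcs}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}\textup{(ii)} and \textup{(iii)}]
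Consider all pairs $m\ne m'$ and all components of $O_m\cap O_{m'}$. If $\ell_m-\ell_{m'}$ equals a constant $b$ on such a component, call the line $\{y:(m'-m)\cdot y=b\}$ \emph{exceptional}. There are countably many exceptional lines.

Let $E\in\Sigma_y\setminus\mathcal N$, and let $m\ne m'$ be maximizing slopes in \eqref{eq:max}. Then
\[
 \ell_m(E)-\ell_{m'}(E)=(m'-m)\cdot y .
\]
Either $y$ lies on an exceptional line with normal $m'-m$, or $E$ lies on a level set of a nonconstant harmonic function. For fixed $y$ only countably many such level sets occur, and each is a countable union of real-analytic arcs. This proves (iii).

If $E$ is critical, there are two nonparallel choices of $m'-m$. Hence $\mathcal C_y$ lies on these arcs unless $y$ is the intersection of two nonparallel exceptional lines. This excludes countably many $y$. For every other $y$, part (i) shows that $\partial\Sigma_y$ is covered by $\mathcal N$, countably many arcs, and countably many sets of dimension at most one. This proves (ii).
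\end{proof}

\section{The Mathieu symbol}\label{sec:mathieu}

\begin{proof}[Proof of Corollary~\ref{cor:mathieu}]
The determinant $D_{k/N}$ has period $2\pi/N$ and total degree at most $N$ in $e^{\pm i\zeta_1},e^{\pm i\zeta_2}$. It is therefore a combination of $1$, $e^{\pm iN\zeta_1}$, and $e^{\pm iN\zeta_2}$; this is Chambers' formula \cite{Ch}. The coefficients of $e^{\pm iN\zeta_1}$ have modulus $|\lambda/2|^N$, and those of $e^{\pm iN\zeta_2}$ have modulus $2^{-N}$. The maximum of $|D_{k/N}|$ over $t$ is within a factor of five of the largest term.

By \eqref{eq:maxdet}, the function $g\coloneqq R(\cdot,0)-\log c_\lambda$ is nonnegative outside $\mathcal N$, and there
\begin{equation}\label{eq:mathieu}
 R(E,y)=\log c_\lambda+\max\{g(E),s_\lambda(y)\}.
\end{equation}
Since $g$ is upper semicontinuous and $\mathcal N$ has empty interior, $\mathcal N$ is empty.

The gradient of $s_\lambda$ is nonzero wherever it exists. Corollary~\ref{cor:max}(ii) and \eqref{eq:mathieu} now give the stated description of $\Sigma_y$. In particular, $\Sigma_0=\{g=0\}$. The function $g$ is continuous, harmonic off $\Sigma_0$, and equal to $\log|E|-\log c_\lambda+o(1)$ at infinity. By the maximum principle, $\{g>0\}$ has no bounded component. So $g$ is the Green function of $\Sigma_0$, and the capacity is $c_\lambda$. Taking the Laplacian of \eqref{eq:mathieu} identifies $\mu_y$. This proves (ii).

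Near $y=0$ we have $s_\lambda(y)=|y_2|$ if $|\lambda|<1$, and $s_\lambda(y)=|y_1|$ if $|\lambda|>1$. In both cases $\mathcal C_0$ is empty. Theorem~\ref{thm:spectrum}(i) applies with $\Omega=\C$, which is not contained in $\Sigma_0$. This proves (i).
\end{proof}

\appendix

\section{Finite-volume estimates}\label{app}

We prove the three parts of Lemma~\ref{lem:finite}, with the notation introduced there.

\subsection{Upper bounds}

Let $X_q$ be admissible, $0\le\eps\le r/2$, and $\theta=t-iy_1$ with $t\in\R$ and $|y_1|\le r$. Put $Y=\Lambda_\eps^{-1}X_q(\theta)\Lambda_\eps$. We claim that, uniformly in $\theta$,
\begin{equation}\label{eq:upper}
 \frac1q\log\max\{|\det Y|,\|\adj Y\|\}\le\frac{R(y_1,\eps)+R(y_1,-\eps)}2+o(1).
\end{equation}
The case $\eps=0$ is Lemma~\ref{lem:finite}(i).

The conjugation multiplies the $(j,l)$ entry by $e^{\eps(d_j-d_l)}$. This factor equals $e^{-\eps(l-j)}$ on the left half of $I$ and $e^{\eps(l-j)}$ on the right half. It is always at most $e^{\eps|j-l|}$. The boundary term becomes $\Lambda_{r-\eps}B_q\Lambda_{r+\eps}$. By \eqref{eq:entries}, up to an error of bounded Hilbert--Schmidt norm, $Y$ is the direct sum of the restrictions of $a^{(y_1,-\eps)}(t)$ to the left half and of $a^{(y_1,\eps)}(t)$ to the right half.

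The commutators of these two operators with the restriction to an interval also have bounded Hilbert--Schmidt norm. So a product of restrictions and the restriction of the product have traces that differ by $O(\sqrt q)$. For $b$ with coefficients in $\ell^1$, the diagonal entries are
\[
 b(t)_{jj}=\sum_{m_1}\widehat b(m_1,0)e^{im_1(t+jh)} .
\]
Since $\alpha$ is irrational, their means over long intervals tend to $\tau(b)$, uniformly in $t$ and for $b$ in compact subsets of $\ell^1$. By polynomial approximation, for each $\delta>0$ and uniformly in $\theta$,
\[
 \frac1{2q}\log\det(Y^*Y+\delta)\longrightarrow\frac{R_\delta(y_1,\eps)+R_\delta(y_1,-\eps)}2,\qquad
 R_\delta(y)\coloneqq\tfrac12\tau\log(|a^y|^2+\delta).
\]
For $\delta\le1$, both $|\det Y|$ and $\|\adj Y\|$ are at most $\delta^{-1/2}\det(Y^*Y+\delta)^{1/2}$. As $\delta\downarrow0$, the continuous functions $R_\delta$ decrease to the finite convex function $R$. By Dini's theorem the convergence is locally uniform. This proves \eqref{eq:upper}.

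\subsection{A boundary condition with large determinant}

Fix $q$. Consider the essentially bounded measurable families $b(\theta)$, $\theta\in\R/2\pi\Z$, of operators on $\ell^2(\Z)$ with $b(\theta)_{j+q,l+q}=b(\theta+qh)_{jl}$. They form a finite von Neumann algebra with trace
\[
 \tau_q(b)=\frac1{2\pi q}\int_0^{2\pi}\tr\bigl(Pb(\theta)P\bigr)\dd\theta .
\]
This algebra contains $\mathcal A$ through $a\mapsto a(\cdot)$, and $\tau_q$ extends $\tau$.

Extend $d_j$ and $\Lambda=\Lambda_r$ periodically to $\Z$. Let $a_0$ be the block-diagonal part of $a$ for the blocks $I+nq$, $n\in\Z$. Write
\[
 a=\Lambda(b_0+b_1)\Lambda,\qquad b_0=\Lambda^{-1}a_0\Lambda^{-1}.
\]
If $j$ and $l$ lie in different blocks, then $|j-l|\ge d_j+d_l$. By \eqref{eq:entries}, $|(b_1)_{jl}|\le Ce^{-r|j-l|}$. So $\|b_1\|\le C_0$, with $C_0>0$ independent of $q$.

Generalized singular numbers satisfy $s_x(b_0+b_1)\le s_x(b_0)+\|b_1\|$ \cite[Lemma~2.5]{FaK}. Hence
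\[
 R(0)=2\tau_q\log\Lambda+\tau_q\log|b_0+b_1|
 \le2\tau_q\log\Lambda+\tau_q\log(|b_0|+C_0).
\]
The operators on the right are block diagonal. With $T(\theta)=Pb_0(\theta)P$, the right side is the mean over $\theta$ of
\[
 q^{-1}\log\bigl[(\det\Lambda_r)^2\det(|T(\theta)|+C_0)\bigr].
\]
Let $\theta_q$ maximize this expression. Write $T(\theta_q)=V|T(\theta_q)|$ with $V$ unitary, and take the constant matrix $B_q=C_0V$. Then
\[
 X_q(\theta_q)=\Lambda_rV\bigl(|T(\theta_q)|+C_0\bigr)\Lambda_r ,
\]
so $|\det X_q(\theta_q)|\ge e^{qR(0)}$. This proves Lemma~\ref{lem:finite}(ii).

\subsection{Small determinants along an orbit}

Suppose that the conclusion of Lemma~\ref{lem:finite}(iii) fails for some sufficiently large $q$. We show that $a$ is invertible.

Let $n\in\Z$. By assumption there is $j\in J$ such that, at $\theta=(n-j)h$,
\[
 q^{-1}\log|\det X_q(\theta)|>\tfrac12\bigl(R(0,\eps)+R(0,-\eps)\bigr)-\eps/5 .
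\]
Write $X=X_q(\theta)$ and $Y=\Lambda_\eps^{-1}X\Lambda_\eps$. By \eqref{eq:upper} and Cramer's rule, uniformly in $n$,
\begin{equation}\label{eq:inverse}
 \|Y^{-1}\|\le e^{\eps q/5+o(q)},\qquad\|X^{-1}\|\le e^{\eps q}\|Y^{-1}\| .
\end{equation}

For $\phi\in\ell^2(\Z)$ put $\psi_l=\phi_{l+n-j}$. Then $\psi_j=\phi_n$ and $(a(\theta)\psi)_l=(a\phi)_{l+n-j}$. By \eqref{eq:admissible},
\[
 XP\psi=Pa(\theta)\psi+\Lambda_r\chi,\qquad
 \chi=B_q\Lambda_rP\psi-\Lambda_r^{-1}Pa(\theta)(1-P)\psi .
\]
For $l'\in I$ and $l\notin I$ we have $|l'-l|\ge d_{l'}+\dist(l,I)$. So \eqref{eq:entries} gives
\[
 \|\chi\|\le C\sum_{l\in\Z}e^{-2r\dist(l,I)}|\psi_l| .
\]
Now $X^{-1}\Lambda_r=\Lambda_\eps Y^{-1}\Lambda_{r-\eps}$ and $d_j\ge q/4$. By \eqref{eq:inverse}, the $j$-th row of this matrix has norm at most $e^{-\eps q/21}$. Therefore
\[
 |\phi_n|\le C_q\sum_{|l-n|\le q}|(a\phi)_l|
 +Ce^{-\eps q/21}\sum_{l\in\Z}e^{-2r(|l-n|-q)_+}|\phi_l| ,
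\]
with constants independent of $n$, and with $C$ independent of $q$. The second convolution kernel has $\ell^1$ norm $O(qe^{-\eps q/21})$, which is below $1/2$ for large $q$. Young's inequality gives $\|\phi\|\le C_q'\|a\phi\|$.

Thus $a^*a$ is invertible, and $v=a(a^*a)^{-1/2}$ is an isometry in $\mathcal A$. Since $\tau(1-vv^*)=0$ and $\tau$ is faithful, $v$ is unitary. Hence $a$ is invertible. This proves Lemma~\ref{lem:finite}(iii).

\begin{thebibliography}{WWYZ23}

\bibitem[Anc83]{An} A. Ancona, \emph{D\'emonstration d'une conjecture sur la capacit\'e et l'effilement}, C. R. Acad. Sci. Paris S\'er. I \textbf{297} (1983), 393--395.

\bibitem[Avi15]{Av} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

\bibitem[AJS14]{AJS} A. Avila, S. Jitomirskaya, and C. Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. \textbf{16} (2014), 1915--1935.

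\bibitem[BO26]{BO} S. Becker and I. Oltman, \emph{Spectra of non-self-adjoint almost Mathieu matrices and the Scottish flag operator}, arXiv:2608.30191.

\bibitem[BT82]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem[Bro86]{Br} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986, 1--35.

\bibitem[Cha65]{Ch} W. G. Chambers, \emph{Linear-network model for magnetic breakdown in two dimensions}, Phys. Rev. \textbf{140} (1965), A135--A143.

\bibitem[CZ10]{CZ} T. J. Christiansen and M. Zworski, \emph{Probabilistic Weyl laws for quantized tori}, Comm. Math. Phys. \textbf{299} (2010), 305--334.

\bibitem[FK86]{FaK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

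\bibitem[FJLX12]{FJLX} J. Fang, C. Jiang, H. Lin, and F. Xu, \emph{On generalized universal irrational rotation algebras and the operator $u+v$}, arXiv:1210.4771.

\bibitem[FK52]{FuK} B. Fuglede and R. V. Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. \textbf{55} (1952), 520--530.

\bibitem[GS26]{GS} D. Giandinoto and B. Shapiro, \emph{Structured perturbations of tridiagonal twisted Toeplitz matrices}, arXiv:2604.20617.

\bibitem[GS08]{GoS} M. Goldstein and W. Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. \textbf{18} (2008), 755--869.

\bibitem[HS22]{HS} R. Han and W. Schlag, \emph{Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles}, preprint, 2022.

\bibitem[Hir67]{Hi} I. I. Hirschman, Jr., \emph{The spectra of certain Toeplitz matrices}, Illinois J. Math. \textbf{11} (1967), 145--159.

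\bibitem[Jit99]{Ji} S. Jitomirskaya, \emph{Metal-insulator transition for the almost Mathieu operator}, Ann. of Math. \textbf{150} (1999), 1159--1175.

\bibitem[JW88]{JW} P. W. Jones and T. H. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. \textbf{161} (1988), 131--144.

\bibitem[Kli91]{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem[KO26]{KO} F. Klopp and I. Oltman, \emph{The spectrum of the discrete Mathieu operator with nonreal coupling}, arXiv:2610.27487.

\bibitem[Mat95]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[Roc70]{Ro} R. T. Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem[Sar82]{Sa} P. Sarnak, \emph{Spectral behavior of quasi periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 377--401.

\bibitem[SS60]{SS} P. Schmidt and F. Spitzer, \emph{The Toeplitz matrices of an arbitrary Laurent polynomial}, Math. Scand. \textbf{8} (1960), 15--38.

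\bibitem[Sod98]{So} M. Sodin, \emph{Hahn decomposition for the Riesz charge of $\delta$-subharmonic functions}, Math. Scand. \textbf{83} (1998), 277--282.

\bibitem[TC04]{TC} L. N. Trefethen and S. J. Chapman, \emph{Wave packet pseudomodes of twisted Toeplitz matrices}, Comm. Pure Appl. Math. \textbf{57} (2004), 1233--1264.

\bibitem[Vog20]{Vo} M. Vogel, \emph{Almost sure Weyl law for quantized tori}, Comm. Math. Phys. \textbf{378} (2020), 1539--1585.

\bibitem[WWYZ23]{WWYZ} X. Wang, Z. Wang, J. You, and Q. Zhou, \emph{Winding number, density of states and acceleration}, arXiv:2304.02486.

\bibitem[WYZ22]{WYZ1} X. Wang, J. You, and Q. Zhou, \emph{Isospectrum of non-self-adjoint almost-periodic Schr\"odinger operators}, arXiv:2206.02400.

\bibitem[WYZ23]{WYZ2} Z. Wang, J. You, and Q. Zhou, \emph{Non-self-adjoint quasi-periodic operators with complex spectrum}, arXiv:2306.04457.

\bibitem[Wol93]{Wo} T. H. Wolff, \emph{Plane harmonic measures live on sets of $\sigma$-finite length}, Ark. Mat. \textbf{31} (1993), 137--172.

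\end{thebibliography}

\end{document}
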